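\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\p}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\lra}{\leftrightarrow}
\newcommand{\nlra}{\nleftrightarrow}
\DeclareMathOperator{\cut}{cut}

\title{A sharp isoperimetric test for percolation\\ and forced merging}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that bond percolation on an infinite graph with isoperimetric profile
$\Phi$ has $p_c<1$ whenever $\sum_n 1/(n\Phi(n))<\infty$, and that this test is
sharp. In particular, isoperimetric dimension larger than one suffices, which
answers a question of Benjamini and Schramm. The underlying estimate holds for
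weighted graphs, with a universal constant. It also gives Benjamini's conjecture
on finite transitive graphs with its predicted exponent, the bound
$p_c\leq C/\deg$ for transitive graphs of superlinear growth, and a positive
answer to the truncation question for long-range percolation in the plane.
The proof forces mergers between blocks of vertices and pays
for each of them with a little time.
\end{abstract}

\section{Introduction}

In Aldous' multiplicative coalescent \cite{Aldous}, two blocks merge at a rate
equal to the product of their masses. In order to study the stochastic block
model, Konarovskyi and Limic \cite{KL} restricted the mergers to a prescribed set
of pairs. The fourth moment bound in their appendix rests on the following
property, which their graphical construction shares with percolation on any
weighted graph:
\begin{equation}\label{key}
\begin{array}{c}
\text{declaring an edge open amounts to merging its endpoints, and the}\\
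\text{merged system is of the same kind, with the rates added up.}
\end{array}
\end{equation}
They combine \eqref{key} with a splitting of the time interval to reassemble
finitely many blocks that had been ground into pieces. The price they pay is the
probability that the required edges are open. We will force mergers everywhere
and at all scales, so that this probability would be zero. Our main observation
is that a forced merger can be paid for with \emph{time} instead: a block whose
total merging rate is $R$ can be forced to merge at the cost of running its clocks
for an extra time of order $1/R$.

We apply this to the question of which graphs have a percolation phase
transition. Let $G$ be an infinite, connected, locally finite graph, and let
$p_c$ be its critical probability for bond percolation. Write $\partial S$ for
the set of edges leaving a vertex set $S$, and let
\[
 \Phi(n)=\inf\{|\partial S|:\ n\leq |S|<\infty\}
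\]
be the \emph{isoperimetric profile}. One says that $G$ has isoperimetric dimension
at least $d$ if $\Phi(n)\geq cn^{1-1/d}$ for some $c>0$. Benjamini and Schramm
\cite{BS} proved that $p_c<1$ when $\Phi$ grows linearly, and asked whether
dimension larger than one is enough. Positive answers under additional geometric
assumptions were given by Kozma \cite{Kozma}, by Teixeira \cite{Teixeira}, and by
Candellero and Teixeira \cite{CT}. Duminil-Copin, Goswami, Raoufi, Severo and Yadin
\cite{DGRSY} treated graphs of bounded degree and dimension larger than four.
The strongest general result known to us is that of Easo, Severo and Tassion
\cite{EST}, which covers uniformly transient graphs, and hence dimension larger
than two.

Theorem~\ref{thm:test} shows that
\begin{equation}\label{test}
 \sum_{n\geq1}\frac1{n\,\Phi(n)}<\infty
\end{equation}
implies $p_c<1$, and that \eqref{test} is the right condition. For example, a
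profile of order $\log n\,(\log\log n)^{1+\varepsilon}$ guarantees a phase
transition, whereas a profile of order $\log n\,\log\log n$ does not. For site
percolation the answer is the same on graphs of bounded degree, and is negative
without a bound on the degrees.

Our estimate is quantitative and allows arbitrary edge weights. For this reason it
settles three further problems.
\begin{enumerate}
\item[(i)] Benjamini \cite{Benjamini} conjectured that a transitive graph with $n$
vertices and diameter $O(n/\log n)$ has a giant cluster at some $p<1$ which does
not depend on $n$. Hutchcroft and Tointon \cite{HT} proved this for diameter
$O(n/(\log n)^a)$, with a universal constant $a$, and with $a=1$ for abelian
Cayley graphs. Theorem~\ref{thm:trans} gives $a=1$ in general.
\item[(ii)] The critical probabilities of transitive graphs of superlinear growth
are bounded away from $1$ \cite{PS,EST}. It was conjectured that they are at most
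$C/\deg$ for a universal $C$, see \cite{EH,EST}. This is also part of
Theorem~\ref{thm:trans}.
\item[(iii)] The truncation question asks whether long-range percolation on $\Z^d$
with non-summable connection probabilities still percolates once all edges longer
than some $N$ are deleted. Special cases go back to \cite{SSV,FL}, and B\"aumler
\cite{Baumler} treated $d\geq3$. Theorem~\ref{thm:trunc} covers every $d\geq 2$.
\end{enumerate}
These comparisons are with the literature known to us, in a subject that is
developing quickly.

Several ideas in the proof come from elsewhere. Letting small blocks merge
first is the principle of Bor\r{u}vka's spanning tree algorithm \cite{Boruvka}.
Contracting a random edge, chosen proportionally to its weight, is the basic step
of Karger's algorithm \cite{KS}, and randomized procedures are used to count cuts
in \cite{EST}. Trading an auxiliary structure against a small increase of the
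parameter is familiar from \cite{AG,DGRSY}, and merging clusters by repeated
sprinkling from \cite{BT}. A different sum over the profile bounds effective
resistances in \cite{BK}. Our argument counts no cutsets, which is why small
weights cause no difficulty.

Section~\ref{sec:network} describes the model and the form of \eqref{key} that we
need. Section~\ref{sec:forced} contains the main estimate, for finite networks.
The theorems are stated and proved in Section~\ref{sec:main}, and
Section~\ref{sec:remarks} discusses their scope. Two counterexamples are
constructed in the appendix.

\subsection{Merging in a network and first consequences}\label{sec:network}

A \emph{network} is a finite or countable set $V$ together with a symmetric
function $J:V\times V\to[0,\infty)$, vanishing on the diagonal, such that
$\sum_yJ(x,y)<\infty$ for every $x$. For disjoint $S,S'\subset V$ put
\[
 J(S,S')=\sum_{x\in S}\sum_{y\in S'}J(x,y),\qquad J(\partial S)=J(S,V\setminus S).
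\]
A set is \emph{connected} if it is connected through pairs with $J(x,y)>0$.

Attach independent exponential variables $\xi_{xy}$ of rate $1$ to the unordered
pairs, and call $\{x,y\}$ \emph{open at time $t$} if $\xi_{xy}\leq tJ(x,y)$. We write
$\p_{tJ}$ for the law of the open graph and $\lra$ for connection in it. Increasing
$tJ$ can only add open edges. If $J(x,y)$ is the product of the masses of $x$ and
$y$ for the pairs in a given relation, and is zero otherwise, this is the
restricted multiplicative merging of \cite{KL}. If $J$ is the adjacency matrix of a
graph, it is bond percolation with $p=1-e^{-t}$.

Let $\cP$ be a partition of $V$ into finitely many blocks, at most one of which is
infinite. The \emph{quotient network} $J_\cP$ has the blocks as vertices and the
weights $J(S,S')$.

\begin{lemma}\label{lem:quotient}
Sample the open graph from $\p_J$, and join two blocks of $\cP$ if some pair between
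them is open. The resulting graph has law $\p_{J_\cP}$.
\end{lemma}

\begin{proof}
Two blocks $S,S'$ fail to be joined with probability
$\prod_{x\in S,\,y\in S'}e^{-J(x,y)}=e^{-J(S,S')}$. Different pairs of blocks
involve different exponential variables.
\end{proof}

In particular, as far as connections are concerned, merging two vertices and
declaring the edge between them open are the same operation.

\section{Forced merging at the price of time}\label{sec:forced}

\subsection{Notation and formulation of the estimate}

For $x\in W\subset V$ and $j\geq0$ let
\[
 \Phi_j(x;W)=\inf\big\{J(\partial S):\ x\in S\subset W,\ S\text{ connected},\
 2^j\leq|S|<2^{j+1}\big\}.
\]
The boundary is always taken in the whole network. Define
\[
 I(W)=\sup_{x\in W}\ \sum_{j\geq0}\frac1{\Phi_j(x;W)},
\]
with the conventions $\inf\emptyset=\infty$, $1/\infty=0$, $1/0=\infty$ and
$I(\emptyset)=0$. For disjoint sets $A,B$ in a finite network put
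\[
 \cut(A,B)=\min\{J(\partial S):\ A\subset S\subset V\setminus B\}.
\]

\begin{proposition}\label{pro:main}
Let $(V,J)$ be a finite network, let $A,B\subset V$ be disjoint and nonempty, and
let $I\in(0,\infty)$ satisfy $I\geq I(V\setminus(A\cup B))$. Then for every
$t\geq12I$,
\[
 \p_{tJ}\{A\nlra B\}\leq\exp\big(-(t-6I)\cut(A,B)\big).
\]
\end{proposition}

The probability that a single minimum cut is closed equals $\exp(-t\cut(A,B))$.
The proposition says that all the other cuts together cost no more than a delay
of $6I$.

\subsection{Auxiliary statements and proof of Proposition~\ref{pro:main}}

\begin{lemma}\label{lem:calculus}
Let $\alpha,\beta\geq0$ with $\alpha+\beta\leq1$, and let
$f(\kappa)=(1-e^{-\kappa\alpha})(1-e^{-\kappa\beta})$. Then for every $\kappa>0$,
\[
 f(\kappa+\tfrac32)\geq f(\kappa)+f'(\kappa).
\]
\end{lemma}

\begin{proof}
If $\alpha\beta=0$ then $f\equiv0$, so assume $\alpha,\beta>0$. We have
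$f'(\kappa)=T_\alpha+T_\beta$, where
\[
 T_\alpha=\alpha e^{-\kappa\alpha}(1-e^{-\kappa\beta})
 =f(\kappa)\,\frac{\alpha}{e^{\kappa\alpha}-1}
\]
and $T_\beta$ is obtained by exchanging $\alpha$ and $\beta$. Let $s\geq0$. The
factors $1-e^{-\kappa\alpha}$ and $1-e^{-\kappa\beta}$ increase with $\kappa$, so
\[
 f'(\kappa+s)\geq e^{-s\alpha}T_\alpha+e^{-s\beta}T_\beta .
\]
Both $z\mapsto z/(e^{\kappa z}-1)$ and $z\mapsto e^{-sz}$ are non-increasing on
$(0,\infty)$. Hence $(e^{-s\alpha}-e^{-s\beta})(T_\alpha-T_\beta)\geq0$, which gives
\[
 f'(\kappa+s)\geq\frac{e^{-s\alpha}+e^{-s\beta}}2\,(T_\alpha+T_\beta)
 \geq e^{-s(\alpha+\beta)/2}f'(\kappa)\geq e^{-s/2}f'(\kappa).
\]
Integrate over $s\in[0,3/2]$ and use $2(1-e^{-3/4})>1$.
\end{proof}

The next lemma gives the price of one forced merger.

\begin{lemma}\label{lem:one}
Let $a,b,v$ be distinct vertices of a finite network with weights $r$, and suppose
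that $R=\sum_yr(v,y)>3/2$. Let $Y$ be a random vertex with
$\p\{Y=y\}=r(v,y)/R$. Construct a network $r^Y$ by multiplying all the weights at
$v$ by $1-3/(2R)$ and then merging $v$ with $Y$. Then
\[
 \p_r\{a\lra b\}\geq\E\big[\p_{r^Y}\{a\lra b\}\big].
\]
\end{lemma}

\begin{proof}
Put $\kappa=R-3/2$. Under $\p_r$, the set of open neighbours of $v$ is distributed
as the set of values taken by a Poisson$(R)$ number of independent copies of $Y$.
By Lemma~\ref{lem:quotient}, the right-hand side is the probability that $a\lra b$
when $v$ is joined instead to a Poisson$(\kappa)$ number of independent copies of
$Y$ and to one further copy. The edges not incident to $v$ have the same law in both
models, and we condition on them.

If these edges connect $a$ to $b$, both conditional probabilities equal $1$.
Otherwise they determine two disjoint clusters $K_a\ni a$ and $K_b\ni b$, and
$a\lra b$ holds exactly when $v$ is joined to both. Put $\alpha=\p\{Y\in K_a\}$ and
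$\beta=\p\{Y\in K_b\}$, so that $\alpha+\beta\leq1$. In the notation of
Lemma~\ref{lem:calculus}, the conditional probability in the first model is $f(R)$.
In the second model, either the Poisson sample hits both clusters, or it hits
exactly one and the further copy hits the other. This has probability
\[
 f(\kappa)+\alpha e^{-\kappa\alpha}(1-e^{-\kappa\beta})
 +\beta e^{-\kappa\beta}(1-e^{-\kappa\alpha})=f(\kappa)+f'(\kappa),
\]
which is at most $f(R)$ by Lemma~\ref{lem:calculus}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{pro:main}]
Put $W=V\setminus(A\cup B)$ and $\Phi_j(x)=\Phi_j(x;W)$. We run a Markov chain whose
states are pairs $(\cP,r)$. Here $r$ is a weight function on $V$, and $\cP$ is a
partition of $V$ with two distinguished blocks $S_A\supset A$ and $S_B\supset B$.
The other blocks are called \emph{free}. At the start $r=tJ$, $S_A=A$, $S_B=B$,
and the free blocks are the singletons of $W$. As long as a free block exists, we
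perform the following step.
\begin{enumerate}
\item Select a free block $S$ with the fewest vertices, and put $R=r(\partial S)$.
\item Choose a pair $(x,y)$ with $x\in S$ and $y\notin S$, with probability
$r(x,y)/R$.
\item Multiply $r$ by $1-3/(2R)$ on all pairs having exactly one vertex in $S$.
\item Merge $S$ into the block containing $y$. This block remains free if it was
free, and distinguished if it was distinguished.
\end{enumerate}
The chain stops after $|W|$ steps. Free blocks are always connected subsets of $W$,
because $r(x,y)>0$ implies $J(x,y)>0$.

We claim that $R\geq6$ at every step, so that the step is well defined, and that
at all times
\begin{equation}\label{invariant}
 (t-6I)\,J\ \leq\ r\ \leq\ tJ .
\end{equation}
Suppose that \eqref{invariant} has held up to the present step. Then $r\geq tJ/2$,
since $t\geq12I$. Let $S$ be the selected block and let $2^j\leq|S|<2^{j+1}$. For
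every $x\in S$,
\[
 R\geq\frac t2J(\partial S)\geq\frac t2\Phi_j(x)\geq6I\,\Phi_j(x)\geq6 .
\]
Consequently, for $x\in S$ and $y\notin S$, the step lowers $r(x,y)$ by at most
\[
 tJ(x,y)\cdot\frac3{2R}\leq\frac{3J(x,y)}{\Phi_j(x)} .
\]
We charge this loss to the vertex $x$ at level $j$.

A vertex is charged at a given level in at most one step. Indeed, $S$ merges either
into a distinguished block, after which its vertices are never selected again, or
into a free block with at least $|S|$ vertices. In the latter case the new block
has at least $2^{j+1}$ vertices. The total loss on a pair $\{x,y\}$, up to and
including the present step, is therefore at most $3IJ(x,y)$ for each of its two
vertices. This proves \eqref{invariant} after the step, and the claim follows by
induction.

Now let $\pi(\cP,r)=\p_{r_\cP}\{S_A\lra S_B\}$. A step of the chain is precisely the
operation of Lemma~\ref{lem:one}, performed in the quotient network $r_\cP$ with
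$a=S_A$, $b=S_B$ and $v=S$. Hence $\pi$ is a supermartingale along the chain. By
Lemma~\ref{lem:quotient}, its initial value is $\p_{tJ}\{A\lra B\}$. At the end
only $S_A$ and $S_B$ remain, and by \eqref{invariant} the final value is
\[
 1-e^{-r(\partial S_A)}\geq1-\exp\big(-(t-6I)\cut(A,B)\big). \qedhere
\]
\end{proof}

\section{Percolation from isoperimetry}\label{sec:main}

Let $(V,J)$ be an infinite network. For a finite nonempty set $A$ put
\[
 \cut(A,\infty)=\inf\{J(\partial S):\ A\subset S,\ |S|<\infty\},
\]
and write $A\lra\infty$ if some vertex of $A$ lies in an infinite open cluster.

\begin{theorem}\label{thm:network}
Suppose that $I(V)\leq I<\infty$ and $t\geq12I$. Then for every finite nonempty $A$,
\[
 \p_{tJ}\{A\nlra\infty\}\leq\exp\big(-(t-6I)\cut(A,\infty)\big).
\]
In particular, every vertex lies in an infinite cluster with probability at least
$1-e^{-t/(2I)}$.
\end{theorem}

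\begin{proof}
Note that $I>0$, since $\Phi_0(x;V)<\infty$. Take finite sets $V_n\supset A$ increasing
to $V$, and merge $V\setminus V_n$ into a single vertex $b$. This changes neither the
boundary weight nor the connectedness of a subset of $V_n$. So
Proposition~\ref{pro:main} applies to $A$ and $B=\{b\}$ with the same $I$, and
$\cut(A,B)\geq\cut(A,\infty)$. By Lemma~\ref{lem:quotient}, the asserted bound holds
for the probability of $\{A\nlra V\setminus V_n\}$. These events increase to
$\{A\nlra\infty\}$.

For the last assertion, let $S$ be a finite set containing $x$. The connected
component of $x$ in $S$ has boundary weight at most $J(\partial S)$ and at least
$\inf_j\Phi_j(x;V)\geq1/I$. Thus $\cut(\{x\},\infty)\geq1/I$, and $t-6I\geq t/2$.
\end{proof}

We turn to unweighted graphs. Since $\Phi$ is non-decreasing, \eqref{test} is
equivalent to $\sum_j1/\Phi(2^j)<\infty$.

\begin{theorem}\label{thm:test}
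\leavevmode
\begin{enumerate}
\item[(a)] Every infinite, connected, locally finite graph satisfies
\[
 p_c\leq1-\exp\Big(-12\sum_{j\geq0}\frac1{\Phi(2^j)}\Big).
\]
In particular $p_c<1$ under \eqref{test}, and hence whenever the isoperimetric
dimension is larger than one.
\item[(b)] Let $\varphi:\N\to[1,\infty)$ be non-decreasing and unbounded, with
$\varphi(n)\leq n^{1/4}$ and $\sum_n1/(n\varphi(n))=\infty$. Then there is an infinite
connected subgraph of $\Z^2$ with $\Phi\geq\varphi/2$ and $p_c=1$.
\end{enumerate}
\end{theorem}

\begin{proof}
For the adjacency matrix we have $\Phi_j(x;V)\geq\Phi(2^j)$, so (a) follows from
Theorem~\ref{thm:network}. The graph in (b) is constructed in
Section~\ref{app:sharp}.
\end{proof}

For the next theorem we need two known facts about a connected, locally finite,
vertex-transitive graph, finite or infinite. Let $v(r)$ be the number of vertices in
a ball of radius $r$, and let $\rho(m)=\min\{r:v(r)\geq m\}$. Below, $c$, $C$ and
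$r_0$ denote positive universal constants, and $c,C$ may change from line to line.
\begin{enumerate}
\item[(F1)] (Coulhon and Saloff-Coste \cite{CSC}; see \cite{LP,TT3} for transitive
graphs.) Every finite nonempty $S$ with $|S|\leq|V|/2$ satisfies
$|\partial S|\geq c|S|/\rho(2|S|)$.
\item[(F2)] (Tessera and Tointon \cite{TT1,TT2}.) If $v(r)\leq r^{3/2}v(1)$ for some
$r\geq r_0$, then $v(m)\leq C(m/r)\,v(r)$ for all $m\geq r$.
\end{enumerate}

\begin{theorem}\label{thm:trans}
There is a universal constant $C$ with the following property. Let $G$ be a
connected, locally finite, vertex-transitive simple graph of degree $D\geq1$.
\begin{enumerate}
\item[(a)] If $G$ is infinite and $\sup_{r\geq1}v(r)/r=\infty$, then $p_c\leq C/D$.
\item[(b)] Suppose that $G$ has $n<\infty$ vertices and diameter $\Delta$. If $u\geq1$
and
\[
 \log\frac1{1-p}\geq Cu\Big(\frac1D+\frac{\Delta\log n}n\Big),
\]
then any two vertices are connected with probability at least $1-e^{-6u}$. Moreover,
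the cluster of any given vertex has at least $(1-e^{-3u})n$ vertices with probability
at least $1-e^{-3u}$.
\end{enumerate}
\end{theorem}

\begin{proof}
Put $\delta=\Delta/n$ in case (b). In case (a) put $\delta=0$ and $n=\Delta=\infty$.
We first show that
\begin{equation}\label{growth}
 v(r)\geq c\min\{Dr^{3/2},\ r/\delta\}\qquad\text{for }1\leq r\leq\Delta .
\end{equation}
For $r<r_0$ this follows from $v(r)\geq D$. Let $r\geq r_0$ and suppose that
$v(r)\leq r^{3/2}v(1)$, since otherwise there is nothing to prove. In case (a), (F2)
contradicts the growth assumption. In case (b), (F2) with $m=\Delta$ gives
$v(r)\geq cr/\delta$. This proves \eqref{growth}. As $\rho(m)\leq\Delta$ for
$m\leq n$, it follows that
\[
 \rho(m)\leq C\big(1+(m/D)^{2/3}+m\delta\big),\qquad m\leq n .
\]

Let $S$ be a finite set with $1\leq|S|=m\leq n/2$. If $m\leq D/2$, every vertex of $S$
has at least $D/2$ neighbours outside $S$. If $m>D/2$, we use (F1). Together,
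\begin{equation}\label{iso}
 \frac1{|\partial S|}\leq
 \begin{cases}
 2/(mD),& m\leq D/2,\\
 C\big(m^{-1/3}D^{-2/3}+\delta\big),& m>D/2.
 \end{cases}
\end{equation}
Summed over dyadic ranges of $m$, the terms not involving $\delta$ form two geometric
series, with total at most $C/D$. In case (a) we obtain $I(V)\leq C/D$, and
Theorem~\ref{thm:network} gives $p_c\leq1-e^{-12C/D}\leq12C/D$.

Consider case (b). Applying \eqref{iso} to the smaller of $S$ and $V\setminus S$, we
see that $1/|\partial S|\leq C(1/D+\delta)$ for every nonempty proper subset $S$. The
sizes above $n/2$ meet at most two dyadic ranges, and there are at most $1+\log_2n$
ranges in all. So for $I=C(1/D+\delta\log n)$, with $C$ large enough, all distinct
vertices $a,b$ satisfy
\[
 I(V\setminus\{a,b\})\leq I,\qquad\cut(\{a\},\{b\})\geq1/I .
\]
Proposition~\ref{pro:main} with $t\geq12uI$ gives
$\p\{a\nlra b\}\leq e^{-(12u-6)}\leq e^{-6u}$. The last assertion is Markov's
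inequality for the number of vertices not connected to $a$.
\end{proof}

Finally, let $d\geq2$ and let $p_z=p_{-z}\in[0,1]$ for $z\in\Z^d\setminus\{0\}$. In the
long-range model \emph{truncated at $N$}, each pair $\{x,y\}$ with
$0<\|x-y\|\leq N$ is open with probability $p_{y-x}$, independently, and all other
pairs are closed.

\begin{theorem}\label{thm:trunc}
Suppose that $\sum_zp_z=\infty$ and that $\{z:p_z>0\}$ contains two linearly
independent vectors. Then the model truncated at $N$ percolates for all large $N$,
and the probability that the origin lies in an infinite cluster tends to $1$ as
$N\to\infty$.
\end{theorem}

\begin{proof}
Let $J(x,y)=p_{y-x}$ if $0<\|x-y\|\leq N$, and $J(x,y)=0$ otherwise. Since
$1-e^{-p_z}\leq p_z$, the truncated model dominates $\p_J$. For a finite set $S$ let
$b_z=|\{x\in S:x+z\notin S\}|$, so that
\[
 J(\partial S)=\sum_{0<\|z\|\leq N}p_zb_z .
\]
At most $b_z$ cosets of $\Z z$ meet $S$. If $z$ and $w$ are linearly independent, a
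point $x$ is determined by the two cosets $x+\Z z$ and $x+\Z w$, and hence
$b_zb_w\geq|S|$. Therefore
\[
 J(\partial S)^2\geq Q_N|S|,\qquad Q_N=\sum p_zp_w,
\]
where the sum is over ordered pairs of linearly independent vectors of norm at most
$N$. It follows that
$I(\Z^d)\leq Q_N^{-1/2}\sum_{j\geq0}2^{-j/2}\leq4Q_N^{-1/2}$.

Fix linearly independent $w_1,w_2$ with $p_{w_1},p_{w_2}>0$. Every nonzero $z$ is
linearly independent of one of them, so for large $N$,
\[
 Q_N\geq\min(p_{w_1},p_{w_2})\sum_{0<\|z\|\leq N}p_z\ \longrightarrow\ \infty .
\]
Once $Q_N\geq48^2$, Theorem~\ref{thm:network} applies with $t=1$ and
$I=4Q_N^{-1/2}$. The origin then lies in an infinite cluster with probability at
least $1-\exp(-\sqrt{Q_N}/8)$.
\end{proof}

\section{Concluding remarks}\label{sec:remarks}

\subsubsection*{Site percolation}

Benjamini and Schramm \cite{BS} work with site percolation and with the outer vertex
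boundary $\partial_VS$, the set of vertices outside $S$ having a neighbour in $S$.
Since $|\partial_VS|\leq|\partial S|$, their hypothesis implies ours. If the degrees
are at most $D$, then $p_c^{\rm site}\leq1-(1-p_c)^{D-1}$ by \cite{GS}. So
Theorem~\ref{thm:test}(a) answers their question positively for site percolation on
graphs of bounded degree. A restriction on the degrees is needed:
Section~\ref{app:site} gives a locally finite graph with $p_c^{\rm site}=1$ and
$|\partial_VS|\geq c|S|/\log(2|S|)$ for all finite nonempty $S$.

\subsubsection*{Scope of the test}

Condition \eqref{test} is sharp as a condition on the profile, but it is not necessary
for an individual graph. A wedge of $\Z^2$ of logarithmic width has $p_c<1$
\cite{Grimmett}, although it violates \eqref{test}. The graph of
Section~\ref{app:sharp} has no phase transition because the delay incurred at each
scale is inherited by all larger scales. This is the accumulation that appears in the
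proof of Proposition~\ref{pro:main}. We have not tried to optimize the constant $12$.

\appendix
\section{Appendix}

This appendix contains the two counterexamples announced above.

\subsection{Sharpness of the test}\label{app:sharp}

\begin{proof}[Proof of Theorem~\ref{thm:test}(b)]
For $k\geq0$ let $j_k=\max\{j:\varphi(2^j)\leq2^k\}$. This is finite, non-decreasing in
$k$, and at least $4k$. Put
\[
 \ell_0=0,\qquad \ell_k=\lfloor j_k/4\rfloor+k\quad(k\geq1),\qquad L_k=2^{\ell_k}.
\]
The sequence $(\ell_k)$ is strictly increasing, and $4^kL_k\leq2^{j_k}$. We have
\[
 \sum_{k\geq0}2^{-k}(j_k+1)=\sum_{j\geq0}\ \sum_{k:\,2^k\geq\varphi(2^j)}2^{-k}
 \geq\sum_{j\geq0}\frac1{\varphi(2^j)}=\infty .
\]
Since $\ell_k\geq(j_k+1)/4$ for $k\geq1$, it follows that
\begin{equation}\label{diverge}
 \sum_{k\geq1}2^{-k}(\ell_k-\ell_{k-1})=\frac12\sum_{k\geq1}2^{-k}\ell_k=\infty .
\end{equation}

\emph{The graph.} The vertices are the points $(x,y)\in\Z^2$ such that
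$L_k\leq x<L_{k+1}$ and $0\leq y<2^k$ for some $k\geq0$. We keep all horizontal edges
between them. If $y$ is an odd multiple of $2^h$, we keep the vertical edge between
$(x,y-1)$ and $(x,y)$ exactly when $L_{h+1}$ divides $x$. Every row is a ray. If $L_k$
divides $x$, then the column at $x$ can be partitioned into vertical paths with $2^k$
vertices each. In particular the column at $L_k$ is a path, and the graph is
connected.

\emph{The profile.} Let $S$ be finite and nonempty, let $m=|\partial S|$, and choose
$k\geq1$ with $2^{k-1}\leq m<2^k$. Each maximal horizontal run in $S$ has a boundary
edge at its right end. So $S$ consists of at most $m$ runs, and contains no vertical
path with $2^k$ vertices. Hence every column that meets $S$, and whose abscissa is a
multiple of $L_k$, contains a boundary edge. There are at most $m$ such columns, so
each run has fewer than $(m+1)L_k$ vertices. Thus
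\[
 |S|\leq m(m+1)L_k\leq4^kL_k\leq2^{j_k},
\]
and $\varphi(|S|)\leq2^k\leq2m$. This gives $\Phi\geq\varphi/2$.

\emph{Absence of percolation.} Fix $p<1$. A \emph{$k$-cell} is a rectangle
$[iL_k,(i+1)L_k]\times[i'2^k,(i'+1)2^k)$, with $i,i'$ integers, all of whose lattice
points are vertices of the graph. It is \emph{blocked} if no open path inside it joins
its left and right sides. This event does not depend on the vertical edges of those
two sides. All $k$-cells are isomorphic. Let $u_k$ be the probability that one is
blocked, so that $u_0=1-p>0$.

The upper and lower halves of a $k$-cell are joined only along its left and right
sides. Each half is a row of $N_k=L_k/L_{k-1}$ cells of order $k-1$. If each half
contains a blocked $(k-1)$-cell, then the $k$-cell is blocked. By independence,
\[
 u_k\geq\big(1-(1-u_{k-1})^{N_k}\big)^2\geq\tfrac14\min\{N_ku_{k-1},1\}^2 .
\]
Suppose that $N_ku_{k-1}<1$ for all large $k$. Then the finite nonnegative numbers
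$g_k=-2^{-k}\log_2u_k$ satisfy
\[
 g_k\leq g_{k-1}-2^{1-k}(\ell_k-\ell_{k-1})+2^{1-k}
\]
for all large $k$, which contradicts \eqref{diverge}. Hence $u_k\geq1/4$ for infinitely
many $k$.

The cells $[L_k,2L_k]\times[0,2^k)$ are blocked independently of each other, so almost
surely infinitely many of them are blocked. Every path from $\{x\leq L_k\}$ to
$\{x\geq2L_k\}$ crosses the $k$th of these cells. Therefore all open clusters are
finite.
\end{proof}

\subsection{Site percolation with unbounded degrees}\label{app:site}

\begin{proposition}
There is an infinite, connected, locally finite graph with $p_c^{\rm site}=1$ in which
every finite nonempty set $S$ satisfies $|\partial_VS|\geq c|S|/\log(2|S|)$.
\end{proposition}

\begin{proof}
For $i\geq0$ put $h_i=1+\lfloor\log\log(i+3)\rfloor$ and $M_i=1+\lfloor\log h_i\rfloor$.
Take the binary tree, with the root in generation $1$. For $2^i\leq k<2^{i+1}$,
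replace each edge between generations $k$ and $k+1$ by a path with $M_i$ edges. Let
$B_i$ be the set of vertices of these paths, omitting from each path its endpoint
nearer to the root, and put the root in $B_0$. Then $|B_i|\geq h_i$. Finally, add
$h_i$ new vertices, the \emph{hubs} of $B_i$, each adjacent to all of $B_i$.

Fix $p<1$. If all hubs of $B_i$ are closed, an open path from $B_{i-1}$ to $B_{i+1}$
must contain a descending tree path through $B_i$. There are fewer than $4^{2^i}$ such
paths, each with $2^iM_i$ vertices. Since $M_i\to\infty$, for large $i$ the probability
that one of them is open is at most $(4p^{M_i})^{2^i}\leq1/2$. So $B_i$ is impassable
with probability at least $(1-p)^{h_i}/2$, independently for different $i$. These
lower bounds are not summable. Almost surely infinitely many $B_i$ are impassable,
and all open clusters are finite.

Now let $S$ be finite and nonempty, and let $S'$ be its set of non-hub vertices. If $S$
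contains a hub of $B_i$, then $B_i\subset S'\cup\partial_VS$. Hence $S$ contains at
most $|S'|+|\partial_VS|$ hubs, and
\[
 |S|\leq2|S'|+|\partial_VS| .
\]
We may assume $S'\neq\emptyset$. Let $i$ be the largest index such that $S'$ meets
$B_i$. A component of $S'$ in the subdivided tree with $b$ branching vertices has at
most $2(b+1)M_i$ vertices, and has $b+1$ children outside $S'$. These children are
distinct for different components, so $|S'|\leq2M_i|\partial_VS|$. All hubs of $B_i$
lie in $S\cup\partial_VS$, so $h_i\leq|S|+|\partial_VS|$. Altogether,
\[
 |S|\leq5M_i|\partial_VS|\leq5\big(1+\log(|S|+|\partial_VS|)\big)\,|\partial_VS|,
\]
which implies the asserted bound.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AG} M.~Aizenman and G.~Grimmett, Strict monotonicity for critical points in
percolation and ferromagnetic models, \emph{J. Stat. Phys.} \textbf{63} (1991).

\bibitem{Aldous} D.~Aldous, Brownian excursions, critical random graphs and the
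multiplicative coalescent, \emph{Ann. Probab.} \textbf{25} (1997).

\bibitem{Baumler} J.~B\"aumler, Truncation of long-range percolation with non-summable
interactions in dimensions $d\geq3$, preprint (2024).

\bibitem{Benjamini} I.~Benjamini, Percolation on finite graphs, preprint (2001).

\bibitem{BK} I.~Benjamini and G.~Kozma, A resistance bound via an isoperimetric
inequality, \emph{Combinatorica} \textbf{25} (2005).

\bibitem{BS} I.~Benjamini and O.~Schramm, Percolation beyond $\Z^d$, many questions and
a few answers, \emph{Electron. Commun. Probab.} \textbf{1} (1996).

\bibitem{BT} I.~Benjamini and V.~Tassion, Homogenization via sprinkling,
\emph{Ann. Inst. H. Poincar\'e Probab. Statist.} \textbf{53} (2017).

\bibitem{Boruvka} O.~Bor\r{u}vka, O jist\'em probl\'emu minim\'aln\'im,
\emph{Pr\'ace Mor. P\v{r}\'irodov\v{e}d. Spol.} \textbf{3} (1926).

\bibitem{CT} E.~Candellero and A.~Teixeira, Percolation and isoperimetry on roughly
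transitive graphs, \emph{Ann. Inst. H. Poincar\'e Probab. Statist.} \textbf{54} (2018).

\bibitem{CSC} T.~Coulhon and L.~Saloff-Coste, Isop\'erim\'etrie pour les groupes et les
vari\'et\'es, \emph{Rev. Mat. Iberoam.} \textbf{9} (1993).

\bibitem{DGRSY} H.~Duminil-Copin, S.~Goswami, A.~Raoufi, F.~Severo and A.~Yadin,
Existence of phase transition for percolation using the Gaussian free field,
\emph{Duke Math. J.} \textbf{169} (2020).

\bibitem{EH} P.~Easo and T.~Hutchcroft, The critical percolation probability is local,
arXiv:2310.10983.

\bibitem{EST} P.~Easo, F.~Severo and V.~Tassion, Counting minimal cutsets and $p_c<1$,
\emph{Forum Math. Pi} \textbf{13} (2025).

\bibitem{FL} S.~Friedli and B.~N.~B. de Lima, On the truncation of systems with
non-summable interactions, \emph{J. Stat. Phys.} \textbf{122} (2006).

\bibitem{Grimmett} G.~Grimmett, Bond percolation on subsets of the square lattice, and
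the threshold between one-dimensional and two-dimensional behaviour,
\emph{J. Phys. A} \textbf{16} (1983).

\bibitem{GS} G.~Grimmett and A.~Stacey, Critical probabilities for site and bond
percolation models, \emph{Ann. Probab.} \textbf{26} (1998).

\bibitem{HT} T.~Hutchcroft and M.~Tointon, Non-triviality of the phase transition for
percolation on finite transitive graphs, \emph{J. Eur. Math. Soc.}; preprint (2021).

\bibitem{KS} D.~Karger and C.~Stein, A new approach to the minimum cut problem,
\emph{J. ACM} \textbf{43} (1996).

\bibitem{KL} V.~Konarovskyi and V.~Limic, Stochastic block model in a new critical
regime and the interacting multiplicative coalescent, \emph{Electron. J. Probab.}
\textbf{26} (2021); arXiv:2003.10958.

\bibitem{Kozma} G.~Kozma, Percolation, perimetry, planarity,
\emph{Rev. Mat. Iberoam.} \textbf{23} (2007).

\bibitem{LP} R.~Lyons and Y.~Peres, \emph{Probability on Trees and Networks},
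Cambridge University Press, 2016.

\bibitem{PS} C.~Panagiotis and F.~Severo, Gap at $1$ for the percolation threshold of
Cayley graphs, \emph{Ann. Inst. H. Poincar\'e Probab. Statist.} \textbf{59} (2023).

\bibitem{SSV} V.~Sidoravicius, D.~Surgailis and M.~E. Vares, On the truncated
anisotropic long-range percolation on $\Z^2$, \emph{Stochastic Process. Appl.}
\textbf{81} (1999).

\bibitem{Teixeira} A.~Teixeira, Percolation and local isoperimetric inequalities,
\emph{Probab. Theory Related Fields} \textbf{165} (2016).

\bibitem{TT1} R.~Tessera and M.~Tointon, A finitary structure theorem for
vertex-transitive graphs of polynomial growth, \emph{Combinatorica} \textbf{41} (2021).

\bibitem{TT2} R.~Tessera and M.~Tointon, Balls in groups: volume, structure and growth,
preprint (2024).

\bibitem{TT3} R.~Tessera and M.~Tointon, Sharp relations between volume growth,
isoperimetry and escape probability in vertex-transitive graphs, preprint (2020).

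\end{thebibliography}

\end{document}
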